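\documentclass[reqno,12pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ac}{\Sigma_{\mathrm{ac}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[A Deift--Killip Theorem for Quasi-Periodic Operators]{A Deift--Killip Theorem for Quasi-Periodic Schr\"odinger Operators at Every Irrational Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

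\begin{abstract}
We prove that square-summable perturbations preserve the absolutely continuous spectrum of every analytic one-frequency Schr\"odinger operator, at every irrational frequency, phase and coupling. This settles the Kiselev--Last--Simon conjecture for these backgrounds, including the subcritical almost Mathieu operator. The same holds for small $C^k$ potentials with a Diophantine frequency vector. The perturbation may contain off-diagonal terms and an unbounded drift of the phase. Sparse examples show that square summability is optimal for each background. The proof combines reducibility, a higher-order Moser--P\"oschel argument and a nonlinear Plancherel inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
Let $V:\T^d=\R^d/\Z^d\to\R$ be continuous, and let $1,\alpha_1,\dots,\alpha_d$ be rationally independent. For $\theta\in\T^d$, set
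\[
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n,\qquad u\in\ell^2(\Z).
\]
Let $L(E)$ be the Lyapunov exponent and put $\cZ=\{E\in\R:L(E)=0\}$. For every $\theta$, this set is an essential support of the absolutely continuous spectrum \cite{DF,LS}. The basic example is the almost Mathieu operator, with $V(\theta)=2\lambda\cos2\pi\theta$. If $|\lambda|<1$, then $\cZ$ is its entire spectrum \cite{BJ}.

Deift and Killip \cite{DK} showed that the absolutely continuous spectrum of the free operator survives every square-integrable perturbation. Kiselev, Last and Simon \cite{KLS03} conjectured that the same is true over any background potential; see also \cite{BL,DLYZ}. The conjecture is known for periodic and finite-gap backgrounds. To our knowledge, it has remained open for the almost Mathieu operator with $0<|\lambda|<1$ at every irrational frequency.

We prove it under either of the following hypotheses. Here $\mathrm{DC}_d(\gamma,\tau)$, with $\gamma>0$ and $\tau>d$, is the set of $\alpha$ such that $\|\langle n,\alpha\rangle\|_\T>\gamma|n|^{-\tau}$ for all $n\in\Z^d\setminus\{0\}$.
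\begin{itemize}
\item[(A)] $d=1$, $\alpha$ is any irrational number, and $V$ is any real-analytic function.
\item[(B)] $\alpha\in\mathrm{DC}_d(\gamma,\tau)$, $k>17\tau+5$ is an integer, and $\|V\|_{C^k}\leqslant\eps_*$, where $\eps_*=\eps_*(\gamma,\tau,d,k)>0$ is the constant of Theorem~\ref{clw}.
\end{itemize}

The perturbed operators are Jacobi matrices
\[
(Ju)_n=a_nu_{n+1}+a_{n-1}u_{n-1}+b_nu_n,\qquad n\geqslant1,\quad u_0=0,
\]
with $a_n>0$ and $b_n\in\R$. Let $\mu$ be the spectral measure of $J$ at the first site, and let $\ac(J)=\{E:\mu'(E)>0\}$. Relations involving $\ac(J)$ are understood up to Lebesgue null sets. Given a sequence of phases $\theta_n\in\T^d$, we measure the deviation of $J$ from the quasi-periodic family by
\begin{equation}\label{eps}
\eps_n=|a_n-1|+|b_n-V(\theta_n)|+\|\theta_{n+1}-\theta_n-\alpha\|_{\T^d}.
\end{equation}

\begin{theorem}\label{main}
Assume (A) or (B).
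\begin{enumerate}
\item If $\sum_n\eps_n^2<\infty$ for some sequence $(\theta_n)$, then $\ac(J)=\cZ$. In particular, for every $\theta\in\T^d$ and every real $W\in\ell^2(\Z)$, the absolutely continuous parts of $H_{V,\alpha,\theta}+W$ and $H_{V,\alpha,\theta}$ are unitarily equivalent.
\item Let $\theta\in\T^d$, and let $\lambda_j\to0$ be real with $\sum_j\lambda_j^2=\infty$. There are integers $n_1<n_2<\cdots$ such that the Jacobi matrix with
\[
a_n=1,\qquad b_n=V(\theta+n\alpha)+\sum_j\lambda_j\delta_{n,n_j}
\]
has no absolutely continuous spectrum.
\end{enumerate}
\end{theorem}

Case (A) has no smallness assumption and no arithmetic condition. It includes operators with mixed spectral type. It also includes Liouville frequencies, for which the spectrum need not be homogeneous \cite{ALSZ}. Since the phases may drift, part (1) goes beyond decaying perturbations. For example, the potential $2\lambda\cos2\pi(n\alpha+n^{s})$ with $|\lambda|<1$ and $0<s<\frac12$ has the same absolutely continuous spectrum as the almost Mathieu operator.

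Part (1) rests on an inequality that requires no decay. Let $T_N(E)$ be the transfer matrix of $J$ across the first $N$ sites.

\begin{theorem}\label{sumrule}
Assume (A) or (B). For every $\eta>0$ there is a compact set $K\subset\cZ$ with $|\cZ\setminus K|<\eta$ and the following property. For every $A\geqslant1$ there is $C=C(V,\alpha,K,A)$ such that
\[
\int_K\log\|T_N(E)\|\,dE\leqslant C\Big(1+\sum_{n=1}^N\eps_n^2\Big)
\]
for all $N$, all sequences $(\theta_n)$, and all $J$ with $A^{-1}\leqslant a_n\leqslant A$ and $|b_n|\leqslant A$.
\end{theorem}

For instance, take $a_n=1$, $\theta_n=\theta+n\alpha'$ and $b_n=V'(\theta_n)$, with $V'$ measurable and $|V'|\leqslant A$. Integrating in $\theta$ and dividing by $N$, we find that the Lyapunov exponent of the new family satisfies
\[
\int_KL_{V',\alpha'}(E)\,dE\leqslant2C\big(\|V'-V\|_{L^2}^2+\|\alpha'-\alpha\|_{\T^d}^2\big).
\]
We make no claim about arbitrary bounded backgrounds, or about the singular part of the perturbed spectrum.

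\subsection{Reducibility}
Eliasson \cite{El} proved reducibility at almost every energy for small analytic potentials with Diophantine frequencies. In one frequency, Avila and Krikorian \cite{AK06} removed the smallness assumption for almost every $\alpha$: almost every energy with zero exponent is reducible. Avila, Fayad and Krikorian \cite{AFK} reached all irrational $\alpha$, with reducibility replaced by conjugacy to a cocycle of rotations. Smooth counterparts are in \cite{AF,FK}.

In finite smoothness, Cai, Lv and Wang \cite{CLW} obtained reducibility with a loss of derivatives independent of $k$. Cai, Gao and He \cite{CGH} combined such fixed-loss estimates with the Moser--P\"oschel argument \cite{MP}. They bounded the spectral gaps by $|m|^{-(k-34\tau)}$, and showed by a sparse construction that the coefficient of $k$ is optimal. We follow them in using fixed-loss reducibility in case (B), and one step of our proof resembles their scheme. One reduces the cocycle at a single energy, moves the energy in the reduced coordinates, and averages at a fixed cost in regularity. They do this at gap edges, and we do it repeatedly at elliptic energies.

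\subsection{Decaying perturbations}
Summable perturbations preserve absolutely continuous spectrum over any background, by trace class scattering theory. For the free operator, Christ and Kiselev \cite{CK} and Remling \cite{Re} treated decay $O(n^{-1/2-\delta})$. The endpoint was reached by sum rules \cite{DK,KS}. It is optimal, as random and sparse examples show \cite{KLS98}.

Killip \cite{Ki} proved the $L^2$ theorem for periodic backgrounds. Damanik, Killip and Simon \cite{DKS} allowed a square-summable distance to the isospectral torus, and our condition on \eqref{eps} is modelled on theirs. Yuditskii \cite{Yu} extended their theorem to all finite-gap sets. These arguments use the band structure of the spectrum, which is absent when the spectrum is a Cantor set.

For more general backgrounds, Breuer and Last \cite{BL} handled random $\ell^2$ perturbations at energies with bounded solutions. For almost reducible quasi-periodic operators, Damanik, Li, You and Zhou \cite{DLYZ} showed that the essential spectrum stays purely absolutely continuous under perturbations with a finite first moment. The background can matter: Last \cite{La} found one whose absolutely continuous spectrum is destroyed by a decaying perturbation of bounded variation.

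\subsection{Main ideas of the proof}
We do not estimate any spectral gap. Instead, we replace the background by a smooth family of rotations that is conjugate to it on most of $\cZ$.

At a typical energy in $\cZ$, six Moser--P\"oschel steps produce a formal Taylor expansion of the invariant section in the energy. Each step solves a cohomological equation twisted by the rotation angle. In one frequency this equation is solvable for every irrational $\alpha$. We show this by passing to the iterates $q_n$, as in \cite{AFK,FK}.

The expansions at different energies are obtained independently. However, they all approximate the same Weyl function in the upper half-plane, so they fit together into a Whitney jet. Whitney extension is classical in KAM theory \cite{Po}. Here it requires no parameter estimates from the KAM scheme. It gives rotations whose angles are $C^4$ and strictly monotone on a whole interval of energies.

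The new family is not holomorphic, so no exact sum rule is available. We extend it almost analytically, a device used for monotonic cocycles by Avila and Krikorian \cite{AK15}. Monotonicity makes the extended dynamics contracting, and this keeps the $\bar\partial$ error quadratic in the perturbation. Stokes' formula then takes the place of the contour integral in \cite{DK,Ki}. Part (2) follows from the same normal form and Pearson's sparse construction \cite{Pe,KLS98}.

\subsection{Organization of the paper}
Section~\ref{s2} states the results we quote and gives spectral criteria in terms of transfer matrices. Section~\ref{s3} constructs the normal form. In Section~\ref{s4} we deduce Theorems~\ref{sumrule} and~\ref{main}(1) from a nonlinear Plancherel inequality, and then prove that inequality. Section~\ref{s5} proves Theorem~\ref{main}(2).

\section{Preliminaries}\label{s2}

We write $\|\cdot\|_s$ for the $C^s$ norm in $\theta$, and $\|\cdot\|_\T$, $\|\cdot\|_{\T^d}$ for the distance to $\Z$, $\Z^d$. We set $2\T^d=\R^d/(2\Z)^d$ and $f_+(\theta)=f(\theta+\alpha)$. The letters $c,C$ denote positive constants that may change from line to line.

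\subsection{Cocycles and the rotation number}
Put
\[
S_E(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix},\qquad
R_\phi=\begin{pmatrix}\cos\phi&-\sin\phi\\ \sin\phi&\cos\phi\end{pmatrix},
\]
and $A_\ell(E,\theta)=S_E(\theta+(\ell-1)\alpha)\cdots S_E(\theta)$. Then
\[
L(E)=\inf_{\ell\geqslant1}\frac1\ell\int_{\T^d}\log\|A_\ell(E,\theta)\|\,d\theta .
\]
The set $\cZ$ is a measurable subset of the spectrum. It is unchanged when $\alpha$ is replaced by $-\alpha$.

The fibered rotation number $\rho(E)\in[0,\frac12]$ of $(\alpha,S_E)$ is continuous and nonincreasing. A conjugacy $B\in C^0(2\T^d,\SL)$ changes it by $\langle\ell,\alpha\rangle/2$ modulo $1$, for some $\ell\in\Z^d$. One has $\ell=0$ if $B$ is homotopic to a constant. For real continuous $\phi$ on $\T^d$, the cocycle $(\alpha,R_\phi)$ has rotation number $\frac1{2\pi}\int\phi$.

By the Deift--Simon inequality \cite{DS}, $\rho'(E)<0$ for almost every $E\in\cZ$. Since $\int_{\rho^{-1}(Y)}|\rho'|\leqslant|Y|$ for Borel sets $Y$, it follows that
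\begin{equation}\label{null}
|Y|=0\quad\Longrightarrow\quad|\cZ\cap\rho^{-1}(Y)|=0 .
\end{equation}

\subsection{Reducibility theorems}
We use the following two results.

\begin{theorem}[{\cite[Theorem 1.2]{AFK}}]\label{afk}
Assume (A). For almost every $E\in\cZ$ there is an analytic $B:\T\to\SL$ such that $B_+^{-1}S_EB$ takes values in $\mathrm{SO}(2,\R)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CLW}}, for Schr\"odinger cocycles]\label{clw}
Let $\alpha\in\mathrm{DC}_d(\gamma,\tau)$ and $k>14\tau+2$. There is $\eps_*(\gamma,\tau,d,k)>0$ with the following property. Suppose that $\|V\|_k\leqslant\eps_*$, that $E$ is in the spectrum, and that for some $\kappa>0$,
\[
\|2\rho(E)-\langle n,\alpha\rangle\|_\T>\kappa(1+|n|)^{-\tau},\qquad n\in\Z^d.
\]
Then for every integer $0\leqslant k'<k-10\tau-3$ there is $B\in C^{k'}(2\T^d,\SL)$ such that $B_+^{-1}S_EB$ is constant.
\end{theorem}

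\subsection{The Weyl function}
Let $H^-_\theta$ be the restriction of $H_{V,\alpha,\theta}$ to $n\leqslant-1$. For $\im z>0$ define
\[
m(z,\theta)=-\langle\delta_{-1},(H_\theta^--z)^{-1}\delta_{-1}\rangle^{-1}.
\]
Then $\im m>0$. Since $V\in C^1$, the map $\theta\mapsto H^-_\theta$ is $C^1$ in operator norm, so $m(z,\cdot)\in C^1(\T^d)$. Also $m=u_0/u_{-1}$, where $u$ is the solution that is square summable at $-\infty$. Hence
\begin{equation}\label{ric}
m_+=z-V-1/m .
\end{equation}

For $x\in\C$ with $\im x>0$, set
\[
G(x)=\frac1{\sqrt{\im x}}\begin{pmatrix}\im x&\re x\\0&1\end{pmatrix}\in\SL .
\]
If $E$ is real and $x(\theta)$ satisfies $\im x>0$ and $x_+=E-V-1/x$, then
\begin{equation}\label{rot}
\im x_+=\frac{\im x}{|x|^2},\qquad G(x_+)^{-1}S_E\,G(x)=R_{\arg x},\qquad \arg x\in(0,\pi).
\end{equation}
Indeed, both real matrices in the second identity multiply the vector $(i,1)^T$ by $x/|x|$.

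\subsection{Whitney extension}\label{whit}
Let $K\subset\R$ be closed. A jet on $K$ is a family of polynomials $(P_E)_{E\in K}$ of degree at most $4$. Its norm is the least $A$ such that, for $0\leqslant j\leqslant4$ and $E,E'\in K$,
\[
|P_E^{(j)}(E)|\leqslant A,\qquad |P_E^{(j)}(E)-P_{E'}^{(j)}(E)|\leqslant A|E-E'|^{5-j}.
\]
There is a bounded \emph{linear} map from jets of finite norm to functions $f\in C^4(\R)$, with the norm $\max_{j\leqslant4}\sup|f^{(j)}|$, such that $f^{(j)}(E)=P_E^{(j)}(E)$ for $E\in K$ and $j\leqslant4$. See \cite[Chapter VI, Theorem 4]{St}.

\subsection{Auxiliary lemmas}
The transfer matrices of $J$ are $T_0=\Id$ and $T_N=\Lambda_N\cdots\Lambda_1$, where
\begin{equation}\label{step}
\begin{gathered}
\Lambda_n=\frac1{a_n}\begin{pmatrix}E-b_n&-1\\a_n^2&0\end{pmatrix}=D_nS_E(\theta_n),\\
D_n=\begin{pmatrix}a_n^{-1}&a_n^{-1}(V(\theta_n)-b_n)\\0&a_n\end{pmatrix}.
\end{gathered}
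\end{equation}
The next two lemmas are standard; compare \cite{LS}. We assume that $a_n$, $a_n^{-1}$ and $b_n$ are bounded.

\begin{lemma}\label{crit}
\emph{(i)} If $K$ is compact and $\sup_N\int_K\log\|T_N\|\,dE<\infty$, then $K\subset\ac(J)$.

\emph{(ii)} There is a finite measure $\nu$, equivalent to Lebesgue measure on $\ac(J)$, such that $\sup_{N,n}\int\|T_NT_n^{-1}\|\,d\nu<\infty$.
\end{lemma}

\begin{proof}
Let $p_n$ be the orthonormal polynomials of $\mu$. The first column of $T_N$ is $(p_N,a_Np_{N-1})^T$. By Carmona's formula \cite[Theorem 2.1]{Si}, the measures $\pi^{-1}(a_N^2p_N^2+p_{N-1}^2)^{-1}dE$ converge weakly to $\mu$. Let $F\subset K$ be compact with $|F|>0$. Since $\log\|T_N\|\geqslant0$, Jensen's inequality gives
\[
\mu(F)\geqslant c\limsup_{N\to\infty}\int_F\|T_N\|^{-2}dE\geqslant c|F|e^{-C/|F|}>0 .
\]
If $\mu'$ vanished on a subset of $K$ of positive measure, we could choose such an $F$ with $\mu(F)=0$. This proves (i).

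For (ii), delete the first row and column of $J$. Let $\tilde\mu$ and $\tilde p_n$ be the resulting measure and polynomials. Finite rank perturbations preserve $\ac$, so $d\nu=\min(\mu',\tilde\mu')\,dE$ is equivalent to Lebesgue measure on $\ac(J)$. The second column of $T_N$ is $-a_1^{-1}(\tilde p_{N-1},a_N\tilde p_{N-2})^T$. Orthonormality gives $\int\|T_N\|^2d\nu\leqslant C$. Now use $\|T_n^{-1}\|=\|T_n\|$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{upper}
If $\eps_n\to0$, then $\ac(J)\subset\cZ$.
\end{lemma}

\begin{proof}
The limit points of $(\theta_n)$ form a nonempty closed set that is mapped into itself by translation by $\alpha$. This set is therefore $\T^d$. If $\theta_{n_i+1}\to\theta$, then $T_{n_i+\ell}T_{n_i}^{-1}\to A_\ell(E,\theta)$ for each $\ell$. By Fatou's lemma, $\int\|A_\ell(E,\theta)\|\,d\nu\leqslant C$ for all $\ell$ and $\theta$. Integration in $\theta$ and Jensen's inequality give $\int e^{\ell L(E)}d\nu\leqslant C$ for all $\ell$. Hence $L=0$ almost everywhere with respect to $\nu$.
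\end{proof}

\section{Energy dependence of the conjugacies}\label{s3}

The goal of this section is the following normal form.

\begin{proposition}\label{nf}
Assume (A) or (B). There are compact sets $K_1\subset K_2\subset\cdots\subset\cZ$ whose union has full measure in $\cZ$, with the following property. Every $E_*\in K_r$ lies in a bounded open interval $I$ on which there are maps $B:I\times\T^d\to\SL$ and $\phi:I\times\T^d\to\R$ such that
\begin{equation}\label{nf1}
B(E,\theta+\alpha)^{-1}S_E(\theta)B(E,\theta)=R_{\phi(E,\theta)},\qquad E\in K_r\cap I.
\end{equation}
Moreover, for all $\theta,\theta'\in\T^d$,
\begin{equation}\label{nf2}
\begin{gathered}
\|B(\cdot,\theta)\|_{C^4(I)}+\|\phi(\cdot,\theta)\|_{C^4(I)}\leqslant C,\qquad \partial_E\phi\leqslant-c\ \text{ on }I\times\T^d,\\
\|B(\cdot,\theta)-B(\cdot,\theta')\|_{C^4(I)}\leqslant C\|\theta-\theta'\|_{\T^d}.
\end{gathered}
\end{equation}
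\end{proposition}

\subsection{A twisted cohomological equation}
In this subsection $d=1$, and $q_n$ are the continued fraction denominators of $\alpha$. Recall that $q_{n+2}\geqslant2q_n$, that $\|q_n\alpha\|_\T\leqslant1/q_{n+1}$, and that $\|\ell\alpha\|_\T\geqslant1/(2q_n)$ for $0<|\ell|<q_n$.

\begin{lemma}\label{coh}
Let $\alpha$ be irrational and let $\varphi\in C^\infty(\T,\R)$ have mean $\bar\varphi$. Suppose that $\|q_n\bar\varphi\|_\T\geqslant n^{-2}$ for all large $n$. Set $Uf=e^{2\pi i\varphi}f_+$. Then for every $f\in C^\infty(\T,\C)$ the equation $(1-U)t=f$ has a solution $t\in C^\infty(\T,\C)$.
\end{lemma}

\begin{proof}
Let $\varphi_j=\sum_{l<j}\varphi(\cdot+l\alpha)$, so that $U^jf=e^{2\pi i\varphi_j}f(\cdot+j\alpha)$. The Fourier multiplier taking $\varphi$ to $\varphi_{q_n}$ is $\kappa_n(\ell)=\sum_{j<q_n}e^{2\pi ij\ell\alpha}$. For $h\leqslant n$ and $0<|\ell|<q_h$,
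\[
|\kappa_n(\ell)|\leqslant\frac{\pi|\ell|\,\|q_n\alpha\|_\T}{2\|\ell\alpha\|_\T}\leqslant\pi|\ell|\frac{q_h}{q_{n+1}} .
\]
The choice $h=n$ and the trivial bound $|\kappa_n|\leqslant q_n$ give $|\kappa_n(\ell)|\leqslant\pi|\ell|$ for all $\ell\neq0$. Now take $h=\lfloor n/2\rfloor$. We use the displayed bound for $|\ell|<q_h$, and $|\ell|\leqslant\ell^2/q_h$ otherwise. This gives $|\kappa_n(\ell)|\leqslant C2^{-n/4}\ell^2$ for $\ell\ne0$. Hence
\[
\|\varphi_{q_n}-q_n\bar\varphi\|_s\leqslant C_s2^{-n/4}\qquad\text{for every }s .
\]
Put $\sigma_n=e^{2\pi i\varphi_{q_n}}$ and $g_n=(1-\sigma_n)^{-1}$. For large $n$ we obtain $|1-\sigma_n|\geqslant n^{-2}$, $\|\sigma_n\|_s\leqslant C_s$ and $\|g_n\|_s\leqslant C_sn^{2s+2}$.

Let $\nabla_nf=f(\cdot+q_n\alpha)-f$ and $\Sigma_n=\sum_{j<q_n}U^j$. Then
\[
(1-U)\Sigma_n=\Sigma_n(1-U)=1-U^{q_n}=(1-\sigma_n)-\sigma_n\nabla_n .
\]
Regard $g_n$ and $\sigma_n$ as multiplication operators, and set $\mathcal D_n=\sigma_n\nabla_ng_n$ and $\mathcal D_n'=g_n\sigma_n\nabla_n$. We get
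\begin{equation}\label{param}
(1-U)\Sigma_ng_n=1-\mathcal D_n,\qquad g_n\Sigma_n(1-U)=1-\mathcal D_n' .
\end{equation}
We have $\|U^jf\|_s\leqslant C_s(1+j)^s\|f\|_s$ and $\|\nabla_nf\|_s\leqslant q_{n+1}^{-1}\|f\|_{s+1}$. Since $q_n$ grows at least exponentially, powers of $n$ can be absorbed, and
\begin{align*}
\|\Sigma_ng_nf\|_s+\|g_n\Sigma_nf\|_s&\leqslant C_sq_n^{s+2}\|f\|_s,\\
\|\mathcal D_nf\|_s+\|\mathcal D'_nf\|_s&\leqslant C_sq_{n+1}^{-1/2}\|f\|_{s+1}.
\end{align*}
Given a large number $Q$, choose $n$ with $q_n\leqslant Q<q_{n+1}$. The second identity in \eqref{param} yields
\begin{equation}\label{apriori}
\|v\|_s\leqslant C_sQ^{s+2}\|(1-U)v\|_s+C_sQ^{-1/2}\|v\|_{s+1},\qquad v\in C^{s+1}.
\end{equation}

Fix $s\geqslant1$ and put $p=2(2s+8)(s+2)+2$. Define
\[
t_n=\Sigma_ng_n(1+\mathcal D_n+\dots+\mathcal D_n^{p-1})f .
\]
By \eqref{param}, $(1-U)t_n=f-\mathcal D_n^pf$. Moreover, $\|t_n\|_{s+1}\leqslant Cq_n^{s+3}$ and $\|\mathcal D_n^pf\|_s\leqslant Cq_{n+1}^{-p/2}$, with $C$ independent of $n$. Apply \eqref{apriori} to $v=t_n-t_{n-1}$ with $Q=q_n^{2s+8}$:
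\[
\|t_n-t_{n-1}\|_s\leqslant Cq_n^{(2s+8)(s+2)-p/2}+Cq_n^{-(s+4)+(s+3)}\leqslant Cq_n^{-1}.
\]
Thus $t_n$ converges in $C^s$ to a solution. Letting $Q\to\infty$ in \eqref{apriori} with $s=0$ shows that $C^1$ solutions are unique. The solution therefore does not depend on $s$, and it is smooth.
\end{proof}

\subsection{The Moser--P\"oschel argument to sixth order}
We call a real energy $E$ \emph{regular} if there are $x_0,\dots,x_6\in C^1(2\T^d,\C)$ with $\im x_0>0$ such that $P(\zeta,\theta)=\sum_{j=0}^6x_j(\theta)\zeta^j$ satisfies
\begin{equation}\label{formal}
P_+=E+\zeta-V-1/P+e,\qquad \|e(\zeta,\cdot)\|_1=O(|\zeta|^7)\quad\text{as }\zeta\to0 .
\end{equation}
Comparing powers of $\zeta$, we see that \eqref{formal} is equivalent to
\begin{equation}\label{hier}
x_{0,+}=E-V-1/x_0,\qquad x_{j,+}-x_j/x_0^2=F_j\quad(1\leqslant j\leqslant6).
\end{equation}
Here $F_1=1$, and $F_j$ is a universal polynomial in $1/x_0,x_1,\dots,x_{j-1}$.

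\begin{lemma}\label{aereg}
Under (A) or (B), almost every $E\in\cZ$ is regular.
\end{lemma}

\begin{proof}
\textbf{Case (A).} By the Borel--Cantelli lemma and \eqref{null}, almost every $E\in\cZ$ satisfies $\|2q_n\rho(E)\|_\T\geqslant n^{-2}$ for all large $n$. Take such an $E$ for which Theorem~\ref{afk} provides $B$. Let $x_0(\theta)$ be the image of $i$ under the M\"obius action of $B(\theta)$. Rotations fix $i$, so $x_0$ is a smooth solution of the first equation in \eqref{hier}, with $\im x_0>0$.

The map $G(x_0)$ is homotopic to a constant. By \eqref{rot}, the function $\varphi=\pi^{-1}\arg x_0$ therefore has mean $2\rho(E)$. The substitution $x_j=t\im x_0$ and \eqref{rot} turn the $j$-th equation into
\begin{equation}\label{teq}
t_+-e^{-2i\arg x_0}\,t=F_j/\im x_{0,+}.
\end{equation}
After multiplication by $e^{2\pi i\varphi}$, this is the equation of Lemma~\ref{coh}. We obtain smooth $x_1,\dots,x_6$ in turn.

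\textbf{Case (B).} Since $k>17\tau+5$ and $\tau>d$, there is an integer $k'$ with
\[
6\tau+d/2+1<k'<k-10\tau-3 .
\]
By \eqref{null}, almost every $E\in\cZ$ satisfies, for some $\kappa>0$,
\begin{equation}\label{dc}
\|4\rho(E)-\langle n,\alpha\rangle\|_\T\geqslant\kappa(1+|n|)^{-\tau},\qquad n\in\Z^d .
\end{equation}
This implies the arithmetic hypothesis of Theorem~\ref{clw}. The resulting constant matrix is not hyperbolic, because $L(E)=0$. It is neither parabolic nor $\pm\Id$, by \eqref{dc} and the transformation rule for $\rho$. After a constant conjugation we thus have $B\in C^{k'}(2\T^d,\SL)$ with
\[
B_+^{-1}S_EB=R_\varrho,\qquad \varrho/2\pi\equiv\rho(E)-\langle\ell,\alpha\rangle/2\pmod 1
\]
for some $\ell\in\Z^d$.

Write $B(i,1)^T=u\,(x_0,1)^T$. Then $u$ has no zeros, $\im x_0>0$, and $x_0$ solves the first equation in \eqref{hier}. The second component of $S_EB(i,1)^T=e^{i\varrho}B_+(i,1)^T$ gives $x_0=e^{i\varrho}u_+/u$. With $x_j=t/u^2$, the $j$-th equation becomes
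\[
t_+-e^{-2i\varrho}t=u_+^2F_j .
\]
On $2\T^d$ its divisors satisfy, by \eqref{dc},
\[
|e^{\pi i\langle n,\alpha\rangle}-e^{-2i\varrho}|\geqslant\tfrac12|e^{2\pi i\langle n,\alpha\rangle}-e^{-4i\varrho}|\geqslant c(1+|n|)^{-\tau}.
\]
Each step therefore loses $\tau$ derivatives in the Sobolev scale. The spaces $H^{k'-j\tau}(2\T^d)$, $0\leqslant j\leqslant6$, are algebras contained in $C^1$. By induction, $x_j\in H^{k'-j\tau}$.
\end{proof}

We next show that the formal expansion describes the Weyl function in the cone $\Gamma=\{\zeta:|\re\zeta|<\im\zeta\}$.

\begin{lemma}\label{cone}
If $E$ is regular, then $\|m(E+\zeta,\cdot)-P(\zeta,\cdot)\|_1=O(|\zeta|^5)$ as $\zeta\to0$ in $\Gamma$.
\end{lemma}

\begin{proof}
Let $y=\im\zeta$ be small, so that $c\leqslant\im P\leqslant|P|\leqslant C$ and $\|e\|_1\leqslant Cy^7$. Put $\Delta=m-P$. From \eqref{ric} and \eqref{formal},
\[
\im m_+=y+\frac{\im m}{|m|^2},\qquad \im P_+\geqslant\frac y2+\frac{\im P}{|P|^2},\qquad \Delta_+=\frac{\Delta}{mP}-e .
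\]
Hence $\delta=|\Delta|(\im m\,\im P)^{-1/2}$ satisfies
\[
\delta_+\leqslant(1-cy)\delta+Cy^7(\im m_+)^{-1/2}.
\]
Taking the supremum over $\theta$ gives
\begin{equation}\label{dest}
\|\delta\|_0\leqslant Cy^6(\inf_\theta\im m)^{-1/2}.
\end{equation}
Since $\im m\geqslant y$, the right side tends to zero. Now $\delta=2\sinh(D/2)$, where $D$ is the hyperbolic distance between $m$ and $P$. It follows that $c\leqslant\im m\leqslant|m|\leqslant C$. A second use of \eqref{dest} gives $\|\Delta\|_0\leqslant Cy^6$.

For a partial derivative $\partial$ in $\theta$, equations \eqref{ric} and \eqref{formal} give
\[
(\partial\Delta)_+=\frac{\partial\Delta}{m^2}+(m^{-2}-P^{-2})\,\partial P-\partial e .
\]
Therefore $\delta'=|\partial\Delta|/\im m$ satisfies $\delta'_+\leqslant(1-y/\im m_+)\delta'+Cy^6$. Taking the supremum again, we get $\|\partial\Delta\|_0\leqslant Cy^5$.
\end{proof}

\subsection{Construction of the normal form}

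\begin{proof}[Proof of Proposition~\ref{nf}]
Let $K_r$ be the set of $E\in[-r,r]$ for which there is a polynomial
\[
P_E(z)=\sum_{j=0}^4x_j(E,\cdot)(z-E)^j
\]
with coefficients in $C^1(\T^d,\C)$ such that $\|x_j(E,\cdot)\|_1\leqslant r$, $\im x_0\geqslant1/r$, and
\begin{equation}\label{Kr}
\|m(z,\cdot)-P_E(z)\|_1\leqslant r|z-E|^5,\qquad z\in E+\Gamma,\quad|z-E|<1/r .
\end{equation}
These sets increase with $r$. By Lemma~\ref{cone}, every regular energy lies in some $K_r$. Note here that $x_0,\dots,x_4$ are determined by $m$, so they are $\Z^d$-periodic.

Inserting \eqref{Kr} into \eqref{ric}, we see that the equations \eqref{hier} for $x_0$ and $x_1$ hold at every $E\in K_r$. In particular, $K_r\subset\cZ$ by \eqref{rot}. By Lemma~\ref{aereg}, $\bigcup_rK_r$ has full measure in $\cZ$.

Let $E,E'\in K_r$ with $0<h=|E-E'|\leqslant1/(10r)$. On the disc of radius $h$ centered at $E+4ih$, the bound \eqref{Kr} holds for both energies. Thus $\|P_E-P_{E'}\|_1\leqslant Ch^5$ on this disc. The difference has degree at most $4$. Cauchy's inequalities at the center and Taylor's formula therefore give
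\begin{equation}\label{jet}
\|P_E^{(j)}(E)-P_{E'}^{(j)}(E)\|_1\leqslant C|E-E'|^{5-j},\qquad0\leqslant j\leqslant4,
\end{equation}
with $C=C(r)$. For larger $h$, \eqref{jet} follows from the bounds on the coefficients. In particular, the maps $E\mapsto x_j(E,\cdot)\in C^1$ are uniformly continuous on $K_r$. The defining conditions then pass to limits, so $K_r$ is compact.

By \eqref{jet}, evaluation at any $\theta$ gives a jet on $K_r$ of norm at most $C$. The difference of the jets at $\theta$ and $\theta'$ has norm at most $C\|\theta-\theta'\|_{\T^d}$. The linear extension of Section~\ref{whit} yields a function $X(E,\theta)$ with $X=x_0$ and $\partial_EX=x_1$ on $K_r$. The map $\theta\mapsto X(\cdot,\theta)\in C^4(\R)$ is bounded and Lipschitz.

Fix $E_*\in K_r$, and choose $I\ni E_*$ so short that $\im X\geqslant1/(2r)$ on $I\times\T^d$. Evaluate $x_0$ and $x_1$ at $E_*$, and set $t=x_1/\im x_0$ and $g=\frac12\re t\in C^1(\T^d)$. Define
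\[
B=G(X)R_{(E-E_*)g},\qquad\phi=\arg X-(E-E_*)(g_+-g).
\]
Then \eqref{nf1} follows from \eqref{rot}, and the norm bounds in \eqref{nf2} follow from those for $X$.

It remains to prove monotonicity. Write $\psi=\arg x_0$. Then $x_1/x_0=t(1-e^{-2i\psi})/(2i)$, and $te^{-2i\psi}=t_+-1/\im x_{0,+}$ by \eqref{teq} with $j=1$. Hence, at $E=E_*$,
\[
\partial_E\arg X=\im\frac{x_1}{x_0}=-\frac12\re\big(t-te^{-2i\psi}\big)=g_+-g-\frac1{2\im x_{0,+}} .
\]
So $\partial_E\phi(E_*,\theta)\leqslant-1/(2r)$ for all $\theta$. Since $\partial_E^2\phi$ is uniformly bounded, shortening $I$ gives $\partial_E\phi\leqslant-1/(4r)$ on $I\times\T^d$.
\end{proof}

\section{Proof of Theorems~\ref{sumrule} and~\ref{main}(1)}\label{s4}

The main estimate is a nonlinear Plancherel inequality for families that are only finitely differentiable in the energy.

\begin{lemma}\label{planch}
Let $I$ be a bounded open interval, $I'\subset I$ a compact interval, and $c_0,C_0>0$. There is $C$ with the following property. Suppose that $\phi_n\in C^4(I,\R)$ and $M_n\in C^4(I,\SL)$, $1\leqslant n\leqslant N$, satisfy
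\[
\phi_n'\leqslant-c_0,\qquad\|\phi_n\|_{C^4(I)}\leqslant C_0,\qquad\eta_n\coloneqq\|M_n-\Id\|_{C^4(I)}\leqslant C_0 .
\]
Then
\[
\int_{I'}\log\|M_NR_{\phi_N}\cdots M_1R_{\phi_1}\|\,dE\leqslant C\Big(1+\sum_{n=1}^N\eta_n^2\Big).
\]
The constant $C$ does not depend on $N$.
\end{lemma}

Before proving the lemma, we use it to obtain the two theorems.

\begin{proof}[Proof of Theorem~\ref{sumrule}]
Take $K=K_r$ with $r$ so large that $|\cZ\setminus K_r|<\eta$. Cover $K$ by finitely many compact intervals $I'$, each contained in an interval $I$ from Proposition~\ref{nf}. For one such $I$, define
\[
\phi_n=\phi(\cdot,\theta_n),\qquad M_n=B(\cdot,\theta_{n+1})^{-1}D_nB(\cdot,\theta_n+\alpha).
\]
The matrix $D_n$ in \eqref{step} is independent of $E$, and $\|D_n-\Id\|\leqslant C\eps_n$. By \eqref{nf2}, $\|M_n-\Id\|_{C^4(I)}\leqslant C\eps_n$, and the numbers $\eps_n$ are bounded in terms of $A$, $V$ and $d$. For $E\in K\cap I$, equations \eqref{step} and \eqref{nf1} give
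\begin{equation}\label{conj}
B(E,\theta_{N+1})^{-1}T_N(E)B(E,\theta_1)=M_NR_{\phi_N}\cdots M_1R_{\phi_1}.
\end{equation}
The right side is defined on all of $I$, and its norm is at least $1$ there. Since $B$ is bounded, Lemma~\ref{planch} gives the required bound on $K\cap I'$. Summing over the cover completes the proof.
\end{proof}

\begin{proof}[Proof of part (1) of Theorem~\ref{main}]
The hypothesis implies that $a_n$, $a_n^{-1}$ and $b_n$ are bounded. Theorem~\ref{sumrule} and Lemma~\ref{crit}(i) give $\cZ\subset\ac(J)$. Lemma~\ref{upper} gives the opposite inclusion.

The operator $H_{V,\alpha,\theta}+W$ is a finite rank perturbation of the direct sum of its two half-line restrictions. After a reflection, the left one is a Jacobi matrix of the type just treated, with frequency $-\alpha$. This change preserves (A), (B) and $\cZ$. Both half-line operators have simple spectrum. The absolutely continuous part of $H_{V,\alpha,\theta}+W$ is therefore unitarily equivalent to two copies of multiplication by $E$ on $L^2(\cZ)$. This description is the same for every $W\in\ell^2$, including $W=0$.
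\end{proof}

\begin{proof}[Proof of Lemma~\ref{planch}]
Put $\mathcal E=(\sum_n\eta_n^2)^{1/2}$. Let $\eta_*>0$ be a small constant, depending only on $c_0$ and $C_0$. At most $\eta_*^{-2}\mathcal E^2$ indices satisfy $\eta_n>\eta_*$. We cut the product at these indices, and bound each removed factor by a constant. By submultiplicativity, it suffices to prove the lemma when $\eta_n\leqslant\eta_*$ for all $n$.

\textbf{Step 1: a recursion in the disc.} Conjugation by the unitary matrix $\frac1{1+i}\big(\begin{smallmatrix}1&-i\\1&i\end{smallmatrix}\big)$ takes $R_\phi$ to $\operatorname{diag}(e^{-i\phi},e^{i\phi})$. It takes $M_n$ to a matrix in $\mathrm{SU}(1,1)$, whose first row we denote by $(\xi_n,\xi_n')$. Thus $M_nR_{\phi_n}$ becomes
\[
\frac1{\sqrt{1-|\beta_n|^2}}\begin{pmatrix}e^{i\psi_n}&0\\0&e^{-i\psi_n}\end{pmatrix}\begin{pmatrix}1&\beta_n\\\bar\beta_n&1\end{pmatrix},
\]
where $\psi_n=\arg\xi_n-\phi_n$ and $\beta_n=e^{2i\phi_n}\xi'_n/\xi_n$. For small $\eta_*$,
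\[
\partial_E\psi_n\geqslant c_0/2,\qquad\|\psi_n\|_{C^4}\leqslant C,\qquad\|\beta_n\|_{C^4}\leqslant C\eta_n .
\]
Write the second column of the product of the first $n$ factors as $d_n(w_n,1)^T$. Then $d_0=1$, $w_0=0$, and
\[
w_n=e^{2i\psi_n}\frac{w_{n-1}+\beta_n}{1+\bar\beta_nw_{n-1}},\qquad
|d_n|=|d_{n-1}|\frac{|1+\bar\beta_nw_{n-1}|}{\sqrt{1-|\beta_n|^2}} .
\]
The full product lies in $\mathrm{SU}(1,1)$. Hence $|d_N|\geqslant1$, and the norm of the product is at most $2|d_N|$. Moreover,
\[
\log|d_N|=\re F+O(\mathcal E^2),\qquad F\coloneqq\sum_{n=1}^N\log(1+\bar\beta_nw_{n-1}).
\]
Fix $\chi\in C_c^\infty(I)$ with $\chi\geqslant0$ and $\chi=1$ on $I'$. Since $\log|d_N|\geqslant0$, it is enough to prove
\begin{equation}\label{goal}
\Big|\int\chi F\,dE\Big|\leqslant C\mathcal E^2 .
\end{equation}

\textbf{Step 2: extension to complex energies.} For $f\in C^4(I)$ and $z=E+iy$ with $y\geqslant0$, put
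\[
f(z)=\sum_{j=0}^3f^{(j)}(E)\frac{(iy)^j}{j!}.
\]
This is a $C^1$ function. With $\bar\partial=\frac12(\partial_E+i\partial_y)$, it satisfies $|\bar\partial f|\leqslant y^3\|f\|_{C^4}$. Extend $\psi_n$ and $\beta_n$ in this way, and denote the extension of $\bar\beta_n$ by $\beta_n^*$. There is $y_0\in(0,1)$ such that for $0\leqslant y\leqslant y_0$,
\[
\im\psi_n\geqslant c_0y/4,\qquad|\beta_n|+|\beta_n^*|\leqslant C\eta_n,\qquad|\beta_n^*-\overline{\beta_n}|\leqslant C\eta_ny .
\]
Define
\[
h_n(z,w)=e^{2i\psi_n(z)}\frac{w+\beta_n(z)}{1+\beta_n^*(z)w},\qquad\varkappa=e^{-c_0y/4}.
\]
Note that $1-\varkappa\geqslant cy$. For $|w|\leqslant1$ and small $\eta_*$,
\begin{equation}\label{contr}
|h_n(z,w)|\leqslant e^{-c_0y/2}(1+C\eta_*y)\bigg|\frac{w+\beta_n}{1+\overline{\beta_n}w}\bigg|\leqslant\varkappa\min\{1,|w|+|\beta_n|\}.
\end{equation}
We can therefore extend $w_n$ by $w_n(z)=h_n(z,w_{n-1}(z))$, and $F$ by $F(z)=\sum_n\log(1+\beta_n^*w_{n-1})$. These functions are $C^1$ on $I\times[0,y_0]$.

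Let $y>0$. By \eqref{contr}, $|w_n|\leqslant\varkappa$ and $|w_n|\leqslant\varkappa|w_{n-1}|+C\eta_n$. Young's convolution inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{Fb}
\|(w_n)\|_{\ell^2}\leqslant C\mathcal E/y,\qquad|F(z)|\leqslant C\sum_n\eta_n|w_{n-1}|\leqslant C\mathcal E^2/y .
\end{equation}

\textbf{Step 3: the $\bar\partial$ estimate.} Since $h_n$ is holomorphic in $w$,
\[
\bar\partial w_n=\partial_wh_n(z,w_{n-1})\,\bar\partial w_{n-1}+(\bar\partial_zh_n)(z,w_{n-1}).
\]
The last term is at most $Cy^3(|w_{n-1}|+\eta_n)$ in modulus. By \eqref{contr}, $h_n(z,\cdot)/\varkappa$ maps the unit disc into itself. The Schwarz--Pick lemma gives
\[
\frac{|\partial_wh_n|}{1-|h_n|^2}\leqslant\frac{|\partial_wh_n|}{1-|h_n/\varkappa|^2}\leqslant\frac{\varkappa}{1-|w|^2}.
\]
Set $v_n=|\bar\partial w_n|/(1-|w_n|^2)$. Since $1-|w_n|^2\geqslant cy$, we obtain
\[
v_0=0,\qquad v_n\leqslant\varkappa v_{n-1}+Cy^2(|w_{n-1}|+\eta_n).
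\]
By Young's inequality and \eqref{Fb}, $\|(v_n)\|_{\ell^2}\leqslant Cy^{-1}\cdot y^2\cdot\mathcal E/y=C\mathcal E$. Consequently,
\begin{equation}\label{dF}
|\bar\partial F|\leqslant C\sum_n\eta_n\big(y^3|w_{n-1}|+v_{n-1}\big)\leqslant C\mathcal E^2 .
\end{equation}

\textbf{Step 4: Stokes' formula.} Take a smooth function $\omega(y)$ that equals $1$ near $0$ and vanishes for $y\geqslant y_0/2$. Put $\tilde\chi=(\chi(E)+iy\chi'(E))\,\omega(y)$. Then $|\bar\partial\tilde\chi|\leqslant Cy$, and
\[
\int\chi F\,dE=2i\iint_{I\times(0,y_0)}\big(F\,\bar\partial\tilde\chi+\tilde\chi\,\bar\partial F\big)\,dE\,dy .
\]
By \eqref{Fb} and \eqref{dF}, the integrand is bounded by $C\mathcal E^2$. This proves \eqref{goal}.
\end{proof}

\begin{remark}
In case (A), analyticity is used only through Theorem~\ref{afk}. For any $V\in C^\infty(\T)$ and any irrational $\alpha$, the same proof shows that if $\sum_n\eps_n^2<\infty$, then $\ac(J)$ contains almost every energy at which the cocycle is smoothly conjugate to rotations. See \cite{AF,FK} for results producing such energies.
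\end{remark}

\section{Proof of Theorem~\ref{main}(2)}\label{s5}

Put $\theta_n=\theta+n\alpha$ and $n_0=0$. By Proposition~\ref{nf}, countably many sets of the form $K_r\cap I$ cover almost all of $\cZ$. We enumerate them and choose the $n_j$ inductively.

Fix one of these sets, together with its maps $B$ and $\phi$. For $E\in I$ define
\begin{gather*}
\Phi_j=\sum_{n_{j-1}<n\leqslant n_j}\phi(E,\theta_n),\qquad
M_j=B(E,\theta_{n_j+1})^{-1}\begin{pmatrix}1&-\lambda_j\\0&1\end{pmatrix}B(E,\theta_{n_j+1}),\\
\Pi_j=M_jR_{\Phi_j}\cdots M_1R_{\Phi_1},\qquad\Pi_0=\Id .
\end{gather*}
By \eqref{conj}, $\|T_{n_j}\|\geqslant c\|\Pi_j\|$ on $K_r\cap I$.

Let $f_j(E,s)=\log\|M_j(E)(\cos s,\sin s)^T\|$, and let $\bar f_j(E)$ be its mean in $s$. The matrix $M_j-\Id$ is nilpotent, with norm comparable to $|\lambda_j|$. Hence $|f_j|\leqslant C|\lambda_j|$ and
\begin{equation}\label{mean}
\bar f_j=\log\frac{\|M_j\|+\|M_j\|^{-1}}2=\frac12\log\Big(1+\frac14\|M_j-\Id\|^2\Big)\geqslant c\lambda_j^2 .
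\end{equation}
Let $\vartheta_j(E)$ be $\Phi_j(E)$ plus a continuous argument of the vector $\Pi_{j-1}(E)e_1$, where $e_1=(1,0)^T$. Put $Y_j=f_j(E,\vartheta_j)-\bar f_j$. Then
\begin{equation}\label{tele}
\log\|\Pi_je_1\|=\sum_{l\leqslant j}\bar f_l+\sum_{l\leqslant j}Y_l .
\end{equation}

Suppose that $n_1,\dots,n_{j-1}$ have been chosen, and let $\ell=n_j-n_{j-1}$. The matrix $\Pi_{j-1}$ and the function $u=\sum_{l<j}Y_l$ are then fixed. They have bounded derivatives on $I$ up to order two. By \eqref{nf2}, $|\vartheta_j'|\geqslant c\ell$ and $|\vartheta_j''|\leqslant C\ell$ on $I$ for large $\ell$.

Let $\mathcal F_j(E,s)=\int_0^s(f_j(E,s')-\bar f_j(E))\,ds'$, which is periodic in $s$. Both $\mathcal F_j$ and $\partial_E\mathcal F_j$ are bounded independently of $n_j$. Integration by parts gives
\[
\int_IuY_j\,dE=\int_I\frac{u}{\vartheta_j'}\Big(\frac{d}{dE}\big[\mathcal F_j(E,\vartheta_j)\big]-(\partial_E\mathcal F_j)(E,\vartheta_j)\Big)dE=O(1/\ell).
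\]
We choose $n_j$ so large that this integral has modulus at most $2^{-j}$ for each of the first $j$ sets in the enumeration.

Now put $s_j=\sum_{l\leqslant j}\lambda_l^2$, so that $s_j\to\infty$. For each fixed set in the enumeration, expanding the square gives
\[
\int_I\Big(\sum_{l\leqslant j}Y_l\Big)^2dE\leqslant C(1+s_j).
\]
By \eqref{mean}, \eqref{tele} and Chebyshev's inequality, $\log\|\Pi_j\|\geqslant cs_j/2$ outside a subset of $I$ of measure $O(1/s_j)$. Thus $\|T_{n_j}\|\to\infty$ in measure on $K_r\cap I$.

Lemma~\ref{crit}(ii) and Fatou's lemma, applied along a subsequence, show that $\ac(J)\cap K_r\cap I$ is a null set. Hence $\ac(J)\cap\cZ$ is null. Since $\lambda_j\to0$, Lemma~\ref{upper} gives $\ac(J)\subset\cZ$. Therefore $J$ has no absolutely continuous spectrum. \qed

\begin{thebibliography}{99}
\bibitem{AF} F. Argentieri and B. Fayad, \emph{Reducibility without KAM}, arXiv:2305.16977.
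\bibitem{AFK} A. Avila, B. Fayad and R. Krikorian, \emph{A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. 21 (2011), 1001--1019.
\bibitem{AK06} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.
\bibitem{AK15} A. Avila and R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015), 271--331.
\bibitem{ALSZ} A. Avila, Y. Last, M. Shamis and Q. Zhou, \emph{On the abominable properties of the almost Mathieu operator with well-approximated frequencies}, Duke Math. J. 173 (2024).
\bibitem{BJ} J. Bourgain and S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002), 1203--1218.
\bibitem{BL} J. Breuer and Y. Last, \emph{Stability of spectral types for Jacobi matrices under decaying random perturbations}, J. Funct. Anal. 245 (2007), 249--283.
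\bibitem{CGH} A. Cai, Y. Gao and J. He, \emph{Polynomial spectral gap estimates for finitely differentiable quasi-periodic Schr\"odinger operators}, arXiv:2610.26977.
\bibitem{CLW} A. Cai, H. Lv and Z. Wang, \emph{Quantitative reducibility of $C^k$ quasi-periodic cocycles}, Ergodic Theory Dynam. Systems (2025); arXiv:2403.09132.
\bibitem{CK} M. Christ and A. Kiselev, \emph{Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results}, J. Amer. Math. Soc. 11 (1998), 771--797.
\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators I: General Theory}, Amer. Math. Soc., 2022.
\bibitem{DKS} D. Damanik, R. Killip and B. Simon, \emph{Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. 171 (2010), 1931--2010.
\bibitem{DLYZ} D. Damanik, X. Li, J. You and Q. Zhou, \emph{Stability of spectral types of quasi-periodic Schr\"odinger operators with respect to perturbations by decaying potentials}, arXiv:2212.03113.
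\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.
\bibitem{DS} P. Deift and B. Simon, \emph{Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension}, Comm. Math. Phys. 90 (1983), 389--411.
\bibitem{El} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992), 447--482.
\bibitem{FK} B. Fayad and R. Krikorian, \emph{Rigidity results for quasiperiodic $\mathrm{SL}(2,\R)$-cocycles}, J. Mod. Dyn. 3 (2009), 479--510.
\bibitem{Ki} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), 2029--2061.
\bibitem{KS} R. Killip and B. Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.
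\bibitem{KLS98} A. Kiselev, Y. Last and B. Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. 194 (1998), 1--45.
\bibitem{KLS03} A. Kiselev, Y. Last and B. Simon, \emph{Stability of singular spectral types under decaying perturbations}, J. Funct. Anal. 198 (2003), 1--27.
\bibitem{La} Y. Last, \emph{Destruction of absolutely continuous spectrum by perturbation potentials of bounded variation}, Comm. Math. Phys. 274 (2007), 243--252.
\bibitem{LS} Y. Last and B. Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999), 329--367.
\bibitem{MP} J. Moser and J. P\"oschel, \emph{An extension of a result by Dinaburg and Sinai on quasi-periodic potentials}, Comment. Math. Helv. 59 (1984), 39--85.
\bibitem{Pe} D. B. Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. 60 (1978), 13--36.
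\bibitem{Po} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.
\bibitem{Re} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm. Math. Phys. 193 (1998), 151--170.
\bibitem{Si} B. Simon, \emph{Orthogonal polynomials with exponentially decaying recursion coefficients}, in Probability and Mathematical Physics, CRM Proc. Lecture Notes 42, Amer. Math. Soc., 2007, 453--463.
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.
\bibitem{Yu} P. Yuditskii, \emph{Killip--Simon problem and Jacobi flow on GMP matrices}, Adv. Math. 323 (2018), 811--865.
\end{thebibliography}

\end{document}
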